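\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\ddc}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\diam}{diam}

\title[H\"older estimates under a Ricci lower bound]{H\"older estimates for complex Monge--Amp\`ere equations under a Ricci lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
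\begin{document}

\begin{abstract}
We prove Ko\l odziej's H\"older estimate with an exponent and a constant that depend on the background K\"ahler metric only through its dimension, lower bounds for its Ricci curvature and volume, and an upper bound for its diameter. The K\"ahler class need not be rational, and the density is an arbitrary $L^p$ function, $p>1$. Uniform H\"older estimates follow for the distance function of the solution and for plurisubharmonic envelopes.
\end{abstract}
\maketitle

\section{Introduction}

On a compact connected K\"ahler manifold $(M,\om)$ of dimension $n$, consider the equation
\begin{equation}\label{MA}
(\om+\ddc\varphi)^n=f\om^n,\qquad \varphi\in\PSH(\om)\cap C^0(M),\quad \sup_M\varphi=0,
\end{equation}
for a density $f\ge0$ of mean one.

Smooth positive densities were treated by Yau \cite{Y}. For $f\in L^p$, $p>1$, Ko\l odziej proved that there is a unique solution and that it is H\"older continuous \cite{K98,K03,K08}; see \cite{DD} for the exponent. The H\"older estimates in these works come from regularizing $\varphi$ in charts or by the exponential map. Their constants involve the charts or the full curvature tensor, and are lost when $(M,\om)$ approaches a singular space.

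Guo, Ko\l odziej, Song and Sturm \cite{GKSS} obtained a uniform H\"older estimate for polarized manifolds with Ricci curvature bounded below and bounded diameter. Guo, Song and Sturm \cite{GSS} deduced a uniform H\"older comparison of distances. These results concern the potential of $\om$ itself relative to a Fubini--Study metric. The application in \cite{GKSS} to Monge--Amp\`ere equations requires $-\log f$ to be quasi-plurisubharmonic.

We prove the uniform estimate for all $L^p$ densities and all K\"ahler classes. Let $\cK(n,D,v)$ be the class of compact connected K\"ahler manifolds of dimension $n$ with
$$
\Ric(\om)\ge-\om,\qquad \diam(M,\om)\le D,\qquad \int_M\om^n\ge v>0 .
$$

\begin{theorem}\label{main}
Let $(M,\om)\in\cK(n,D,v)$, $p>1$, and let $\varphi$ solve \eqref{MA}. There are $\alpha=\alpha(n,D,v,p)>0$ and $C$, depending only on $n,D,v,p$ and an upper bound for $\|f\|_{L^p(\om^n)}$, such that
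$$
|\varphi(x)-\varphi(y)|\le C\,d_\om(x,y)^\alpha,\qquad x,y\in M .
$$
If $f$ is smooth and positive, then $\om_\varphi=\om+\ddc\varphi$ also satisfies $d_{\om_\varphi}\le C\,d_\om^{\alpha/2}$.
\end{theorem}

The same is true of the obstacle problem. Write $P_\om u$ for the largest $\om$-psh function below $u$.

\begin{theorem}\label{env}
Let $(M,\om)\in\cK(n,D,v)$ and $0<\delta\le1$. If $\|u\|_{C^\delta(d_\om)}\le A'$, then $\|P_\om u\|_{C^\alpha(d_\om)}\le C$, where $\alpha>0$ depends only on $n,D,v,\delta$, and $C$ also on $A'$.
\end{theorem}

Both theorems follow from the next one, which says that a Bernstein--Markov inequality with polynomial constant forces H\"older continuity.

\begin{theorem}\label{BMthm}
Let $(M,\om)\in\cK(n,D,v)$, and let $\Phi$ be continuous and $\om$-psh with $|\Phi|\le A'$. Suppose that for all real $k\ge1$ and all continuous $h\in\PSH(k\om)$,
\begin{equation}\label{BM0}
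\sup_M(h-k\Phi)\le\log\int_Me^{h-k\Phi}\om^n+A\log k+A'.
\end{equation}
Then $\|\Phi\|_{C^\alpha(d_\om)}\le C$, where $\alpha>0$ depends only on $n,D,v,A$, and $C$ also on $A'$.
\end{theorem}

\noindent\textit{Remark:} The exponent is not effective. The proof depends on one recent result, the separation theorem of Dai and Liu \cite{DL}, which is stated as Theorem \ref{DLthm} in the form we use.

\medskip
Here is the idea. Following \cite{GSS}, we project a neighborhood of a point $x$ to $\C^n$ and push $\theta=\om+\ddc\Phi$ forward. In \cite{GSS} the H\"older continuity of $\Phi$ is the hypothesis, whereas we must show that the normalized mass of the direct image decays like a power of the radius. For this we introduce a number $\gamma(k,E)$ measuring how singular at $x$ a $k\theta$-psh function of energy $E$ can be. It is modeled on the reciprocal of C.~Li's normalized volume \cite{CLi}. The Ricci bound makes $\gamma$ almost decreasing in $E$, through the plurisubharmonic variation of twisted K\"ahler--Einstein metrics due to Schumacher and P\u aun \cite{S,P}. This replaces Berndtsson's theorem on Bergman kernels \cite{B}, for which we have no line bundle. The main step shows that if $\gamma$ barely changes between $k$ and a much larger $k'$, then a mass bound of order $1/k$ improves to one of order $1/k'$. Since $\gamma$ is bounded, it can drop only a bounded number of times. The projection may contract small curves through $x$, in which case the argument stalls. We then restart it at a smaller scale, and volume comparison bounds the number of restarts.

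Section 2 constructs the projections and Section 3 proves an extension lemma. Section 4 bounds oscillation by mass, and Section 5 proves the decay of the mass. Theorem \ref{BMthm} is proved in Section 6, and Theorems \ref{main} and \ref{env} in Section 7.

\section{Local projections}

Fix $(M,\om)\in\cK(n,D,v)$ and put $\mu=\om^n$, $V=\mu(M)$. Integrals and norms are taken with respect to $\mu$. Positive constants $c,C$ depend only on $n,D,v$ unless stated otherwise. We use freely the standard consequences of the Ricci bound \cite{PLi}: $cr^{2n}\le\mu(B(x,r))\le Cr^{2n}$ for $r\le1$, the gradient estimate, and the Poincar\'e, weak Harnack and mean value inequalities. In particular,
\begin{equation}\label{mean}
e^{h(z)}\le Cr^{-2n}\int_{B(z,r)}e^h\qquad\text{if }h\in\PSH(k\om),\ r\le1,\ kr^2\le1 .
\end{equation}

\begin{theorem}[Dai--Liu \cite{DL}]\label{DLthm}
Given $n$ and $v,\sigma>0$, there are $\ep,C>0$ with the following property. Let $B(y,1/\ep)$ be a relatively compact ball in a K\"ahler manifold of dimension $n$, with $\Ric\ge-\ep$ and $\mathrm{Vol}\,B(y,1)\ge v$. Suppose it is $\ep$-close, in the pointed Gromov--Hausdorff sense, to a ball about the vertex of a metric cone. Then for any $z,z'\in B(y,1)$ at distance at least $\sigma$, there is a holomorphic function $F$ on $B(y,2)$ with $|F|\le C$ and $|F(z)-F(z')|\ge1$.
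\end{theorem}

By \cite{CC} and \cite[Theorem 1.4]{LS}, each ball $B(y,r)\subset M$, $r\le1$, contains a ball of radius $4\sigma r$ that embeds holomorphically in $\C^n$. Here $\sigma=\sigma(n,D,v)\le1/100$ is now fixed. Call $r\le 1$ \emph{separating at $y$} if there is a holomorphic map $F:B(y,r)\to\C^{N_0}$, $N_0\le C$, with
$$
F(y)=0,\qquad |dF|\le C/r,\qquad |F(z)-F(z')|\ge1\ \text{ whenever }d_\om(z,z')\ge\sigma r .
$$
Such an $F$ has generic rank $n$: its fibers near the center of the embedded ball are compact analytic subsets of that ball, hence finite. Theorem \ref{DLthm}, applied to the pairs in a fine net, shows that $r$ is separating if $M$ is close to a cone at $y$ at scale $r$. By Bishop--Gromov monotonicity and the almost volume cone theorem \cite{CC}, there is $I=I(n,D,v)$ such that for every $y$,
\begin{equation}\label{count}
\text{at most $I$ of the intervals $(2^{-i-1},2^{-i}]$, $i\ge0$, contain a nonseparating radius.}
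\end{equation}

\begin{lemma}\label{proj}
For $x\in M$ and $r\le1$ there are $\rho\in[cr,r]$ and a holomorphic map $\pi:B(x,\rho)\to\C^n$ of generic rank $n$, with $\pi(x)=0$ and $|d\pi|\le C/\rho$, such that the component of $\{|\pi|<e^6\}$ containing $x$ lies in $B(x,\rho/4)$.
\end{lemma}

\begin{proof}
Take a separating $\rho\in[cr,r]$ with map $F$. For a Gaussian linear map $L:\C^{N_0}\to\C^n$ and $|F(y)|\ge1$, the probability that $|LF(y)|<\delta$ is at most $C\delta^{2n}$. So we can choose $L$ with $\|L\|\le C$ such that $LF$ has generic rank $n$ and
$$
\mu\big(\{|LF|<\delta\}\setminus B(x,\sigma\rho)\big)\le C\delta^{2n}\rho^{2n}.
$$
If $\{|LF|<\delta/2\}$ met every sphere about $x$ of radius in $[\rho/8,\rho/4]$, the set on the left would contain $c/\delta$ disjoint balls of radius $c\delta\rho$. For a small constant $\delta$ this is impossible. Put $\pi=2e^6\delta^{-1}LF$.
\end{proof}

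We call $\pi$ a \emph{projection of scale $\rho$} at $x$. We always take $\rho\le\rho_0$, a small constant fixed in Lemma \ref{skoda}. For $t\ge-6$ let
$$
\B_t=\{\zeta\in\C^n:|\zeta|<e^{-t}\},\qquad \Om_t=\text{the component of $\pi^{-1}(\B_t)$ containing $x$},
$$
and $r(t)=\sup_{\Om_t}d_\om(x,\cdot)$. The map $\pi:\Om_t\to\B_t$ is proper and surjective, though it may have fibers of positive dimension. Its degree $d_t$ is nonincreasing, and the bound on $d\pi$ gives $d_t\le d$ for a uniform integer $d$. That bound also shows that
\begin{equation}\label{nbhd}
\Om_t\text{ contains the $c\rho e^{-t}$-neighborhood of }\Om_{t+1}.
\end{equation}
The next lemma is a version of \cite[Lemma 1]{GSS}.

\begin{lemma}\label{root}
If $h$ is holomorphic on $\Om_t$ and $|h|\le1$, then $|h-h(x)|\le Ce^{-s/d}$ on $\Om_{t+s}$.
\end{lemma}

\begin{proof}
The polynomial $P(\zeta,Y)=\prod_{\pi(y)=\zeta}(Y-h(y))$ has bounded holomorphic coefficients on $\B_t$, and $P(\pi,h)=0$. By the Schwarz lemma, $|P(0,h)|\le Ce^{-s}$ on $\Om_{t+s}$. So the connected set $h(\Om_{t+s})$ is covered by $d$ discs of radius $Ce^{-s/d}$.
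\end{proof}

For a closed positive $(1,1)$-current $T$ define the \emph{mass}
$$
m_T(t)=e^{(2n-2)t}\int_{\Om_t}T\wedge(\ddc|\pi|^2)^{n-1}.
$$
It is nonincreasing, by Lelong's monotonicity for $\pi_*(T|_{\Om_t})$. If $\theta=\om+\ddc\Phi\ge0$, Jensen's formula for the trace $\pi_*\Phi$ gives
\begin{equation}\label{jensen}
m_\theta(t')\le m_\om(t)+\frac{C}{t'-t}\osc_{\Om_t}\Phi,\qquad t'>t .
\end{equation}
For smooth $T$, solve $\ddc W=\pi_*(T|_{\Om_t})$ on $\B_{t+1}$ with $W\le0$ and mean value at least $-Cm_T(t)$. We call $w=W\circ\pi$ the \emph{trace potential} of $T$ at level $t$. It is psh on $\Om_{t+1}$, and $\ddc w\ge T$ because this holds off the preimage of the branch locus.

We will use Skoda's estimate in $\C^n$ in this form \cite{GZ}: if $U\le0$ is psh on $\B_s$ and $\sup_{\B_{s+1}}U\ge-1$, then $e^{-cU}$ has mean at most $C$ on $\B_{s+1}$. Let $\cR$ be the ramification divisor of $\pi$, and let $|Z|$ denote Lebesgue measure.

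\begin{lemma}\label{skoda}
\begin{enumerate}
\item[(a)] If $u\le0$ and $\ddc u\ge-\rho^{-2}\om$ on $\Om_{-5}$, and $\sup_{\Om_{-1}}u\ge-1$, then $\int_{\Om_0}e^{-cu}\le C\rho^{2n}$.
\item[(b)] $m_{[\cR]}(0)\le C$, and $\mu(\Om_0\cap\pi^{-1}Z)\le C|Z|^c$ for Borel sets $Z\subset\B_0$.
\item[(c)] For $t\ge-2$, the trace potential of $T$ at level $t$ satisfies
$$\mu(\Om_{t+2}\cap\{w<-\lambda\})\le Ce^{-c\lambda/m_T(t)}.$$
\item[(d)] $m_\om(2t)\le Cr(t)^2$ for $t\ge\log(1/\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we rescale $\om$ by $\rho^{-2}$, so that $\Ric\ge-\rho_0^2\om$.

(a) Let $w$ be the trace potential of $\om$ at level $-6$. By \eqref{nbhd} and the weak Harnack inequality along chains of balls, $u$ and $w$ are bounded in $L^1(\Om_{-2})$. Replacing $u$ by $u+2w$, we may assume $\ddc u\ge\om$ and $\int_{\Om_{-2}}|u|\le C$. Let $L$ be large, $\rho_0^2\le1/L$, and $\psi=u/L+e^{u/L}$. Then
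$$\ddc\psi+\Ric\ge L^{-2}e^{u/L}\sqrt{-1}\,\partial u\wedge\bar\partial u .$$
Take a cutoff $\chi$ equal to $1$ on $[-1,0]$ and $0$ on $(-\infty,-2]$. The K\"ahler manifold $\Om_{-2}$ is weakly pseudoconvex, so the $L^2$ estimate \cite{D} solves $\bar\partial\xi=\bar\partial\chi(u/L)$ with
$$\int_{\Om_{-2}}|\xi|^2e^{-\psi}\le C\mu(\Om_{-2}\cap\{u\le-L\})\le C/L .$$
The holomorphic function $F=\chi(u/L)-\xi$ has $\int|F-1|^2\le C/L$ and $\int|F|^2e^{-u/L}\le C$. For a large constant $L$, the mean value inequality gives $|F|\ge1/2$ on $\Om_0$.

(b) Let $J=(\ddc|\pi|^2)^n/\om^n$. Then $J\le C$, $\sup_{\Om_{-1}}J\ge c$, and $\ddc\log J-\Ric$ is a fixed positive multiple of $[\cR]$. As in (a), $\log J$ is bounded in $L^1(\Om_{-2})$. Integration by parts against a cutoff function of $|\pi|^2$ bounds $m_{[\cR]}(0)$. By (a), $\mu(\Om_0\cap\{J<\delta\})\le C\delta^c$. Hence $\mu(\Om_0\cap\pi^{-1}Z)\le C\delta^c+C|Z|/\delta$, and we take $\delta=|Z|^{1/2}$.

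(c) Combine (b) with Skoda's estimate for $W$.

(d) Put $r=r(t)$. Since $m_\om(0)\le C\rho^2$, we may assume $r$ is small. Apply (c) to a second projection, of scale a large multiple of $r$. This gives $w\le0$ on $\Om_t$ with $\ddc w\ge\om$ and $\mu\{w<-\lambda\}\le Ce^{-c\lambda/r^2}$. The map $\pi$ multiplies measures by at most $C\rho^{-2n}\le e^{Ct}$. So the nonpositive psh function $\pi_*w$ on $\B_t$ has mean at least $-Ctr^2$ on $\B_{2t}$, and Jensen's formula gives (d).
\end{proof}

Covering $M$ by boundedly many sets $\Om_0$, we obtain
\begin{equation}\label{gskoda}
\int_Me^{-c(u-\sup u)}\le C,\qquad u\in\PSH(\om).
\end{equation}
Ko\l odziej's $L^\infty$ bound for \eqref{MA} depends only on $n$, $p$, $\|f\|_p$ and the constants in \eqref{gskoda}; see \cite[Theorem A]{DGG}. It is therefore uniform on $\cK(n,D,v)$. Solving \eqref{MA} for a smooth majorant of $F$ gives the following.

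\begin{corollary}\label{aux}
For $q>1$ there are $c_q,C_q>0$ such that, if $F\ge0$ is bounded and upper semicontinuous and $\|F\|_q\le c_q$, then some K\"ahler form $\om_g=\om+\ddc g$ satisfies $\om_g^n>F\om^n$ and $-C_q\le g\le0$.
\end{corollary}

\section{An extension lemma}

We need a substitute for the Ohsawa--Takegoshi theorem that does not use a line bundle. The tool is the following Keller--Osserman estimate. If $\Ric(\om')\ge-\om'$ on $M$, $\delta\le1$, and $u\ge0$ is smooth, then
\begin{equation}\label{KO}
\Delta'u\ge Lu^2-u\ \text{ on }B'(y,2\delta)\quad\Longrightarrow\quad u\le \frac{C_n}{L\delta^2}\ \text{ on }B'(y,\delta).
\end{equation}
Here $L>0$, primes refer to $\om'$, and $\Delta'=\tr_{\om'}\ddc$. It follows from the maximum principle for $(4\delta^2-d'(y,\cdot)^2)^2u$ and Laplacian comparison.

\begin{lemma}\label{schwarz}
There is $C_0$ such that, if $r\le1/20$ and $\om'$ is a K\"ahler metric with $\Ric(\om')\ge-\om'+C_0r^{-2}\om$, then $B'(y,1)\subset B(y,r)$ for all $y$.
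\end{lemma}

\begin{proof}
Call $(y,z)$ an $s$-pair if $d_\om(y,z)=s$. Its length is $\delta=d'(y,z)$, and it is \emph{tight} if $B'(y,2\delta)\subset B(y,5s)$. If it is not tight, subdividing an $\om'$-geodesic gives an $s$-pair in $B'(y,2\delta)$ of length at most $2\delta/5$. By compactness, repeating this leads in finitely many steps to a tight $s$-pair in $B'(y,4\delta)$ of length at most $\delta$.

Suppose the lemma fails. Then there is a tight $r$-pair $(y_0,z_0)$ of length less than $1$. Put $s_i=10^{-i}r$. The $\om'$-geodesic joining a tight $s_i$-pair $(y_i,z_i)$ of length $\delta_i$ contains an $s_{i+1}$-pair of length at most $\delta_i/10$. We thus get a tight $s_{i+1}$-pair in $B'(y_i,2\delta_i)\subset B(y_i,5s_i)$. Hence $B'(y_i,2\delta_i)\subset B(y_I,20s_i)$ for $0\le i\le I$.

By \eqref{count}, one of these radii $20s_i$ is separating at $y_I$. So there is a holomorphic function $F$ on $B'(y_i,2\delta_i)$ with $|dF|_\om\le C/s_i$ and $|F(y_i)-F(z_i)|\ge1$. Let $u=|\partial F|^2_{\om'}$. The Bochner formula and the Cauchy--Schwarz inequality give $\Delta'u\ge cC_0u^2-u$. By \eqref{KO}, $u\le C/(C_0\delta_i^2)$ on $B'(y_i,\delta_i)$, so $1\le C/C_0$. This is false for large $C_0$.
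\end{proof}

Fix a projection of scale $\rho$. Take a smooth nondecreasing $\chi$ with $\chi(y)=y-3$ for $y\le1$ and $\chi(y)=0$ for $y\ge5$. For $t\ge1$ put
$$
G_t=\chi\big(\log(|\pi|^2+e^{-2t})\big)\ \text{ on }\Om_{-5},\qquad G_t=0\ \text{ elsewhere}.
$$
Then $-2t-3\le G_t\le0$ and $\ddc G_t\ge-C\rho^{-2}\om$. On $\Om_0$, the form $\ddc G_t$ is the pullback of the Fubini--Study metric by $e^t\pi$. Set $K=C_1\rho^{-2}\ge2$, with $C_1$ a large constant. In particular $G_t\in\PSH(K\om)$.

\begin{lemma}\label{ext}
Let $k>0$, let $\psi,h\in\PSH(k\om)$ be continuous, and let $z\in\Om_{t+1}$, $t\ge1$. There is a smooth $h'\in\PSH((k+K)\om)$ with
$$
\int_Me^{h'-\psi}\le C(k+K)^n,\qquad h'(z)\ge h(z)-\log\|e^{h-\psi}\|_{L^2(\Om_t)}-Ct .
$$
\end{lemma}

\begin{proof}
By uniform approximation, assume $\psi$ and $h$ are smooth. By the Aubin--Yau theorem there is a K\"ahler form $\om'=(k+K)\om+\ddc h'$ with
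$$\om'^n=e^{h'-\psi-3nG_t}\om^n .$$
Integration gives the first inequality. We have
$$\Ric(\om')\ge-\om'+(K-1)\om+3n\ddc G_t .$$
For large $C_1$, Lemma \ref{schwarz} and \eqref{nbhd} give $B'(z,1)\subset\Om_0$. There the Chern--Lu inequality for $u=\tr_{\om'}\ddc G_t$ reads $\Delta'u\ge-u+3u^2-2u^2$. By \eqref{KO}, $u\le C$ on $B'(z,1/2)$. So $e^t\pi$ is uniformly Lipschitz from this ball to $\mathbb P^n$, and $B'(z,c)\subset\Om_t$.

Add a constant to $h$ so that $F=e^{h-\psi-3nG_t}1_{\overline\Om_t}$ has $L^2$ norm $c_2$, and take $g$ from Corollary \ref{aux}. On $\Om_t$ we have $\om_g^n\ge e^{h-h'}\om'^n$. Hence $u=e^{(h+g-h')/n}$ satisfies
$$\Delta'\log u\ge\tfrac1n\tr_{\om'}\om_g-1\ge u-1$$
there. By \eqref{KO}, $h'(z)\ge h(z)-C$. Since $G_t\ge-5t$, the second inequality follows.
\end{proof}

Call $(\pi,\Phi,\tau)$ \emph{$A$-admissible} if $\pi$ is a projection of scale $\rho$ at $x$, $\Phi\in\PSH(\om)$ is continuous,
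$$K\le e^\tau,\qquad |\Phi|\le\rho^2\tau\ \text{ on }M,$$
and for all $k\ge1$ and continuous $h\in\PSH(k\om)$,
\begin{equation}\label{BM}
\sup_{\Om_\tau}(h-k\Phi)\le\log\int_Me^{h-k\Phi}+A(\tau+\log k).
\end{equation}
Note that $|K\Phi|\le C\tau$. From now on constants may depend on $A$, and $\tau$ is assumed large in terms of all constants chosen.

Apply Lemma \ref{ext} to $k\Phi/2$ and $h/2$, and then \eqref{BM} to $h'$. This localizes \eqref{BM}:
\begin{equation}\label{LBM}
\sup_{\Om_{t+1}}(h-k\Phi)\le\log\int_{\Om_t}e^{h-k\Phi}+C(t+\log k),\qquad t\ge\tau .
\end{equation}
The next two sections prove the following.

\begin{proposition}\label{core}
If $(\pi,\Phi,\tau)$ is $A$-admissible and $\tau$ is large, then
$$\osc_{\Om_{C\tau}}\Phi\le C\tau\big(r(\tau)^2+e^{-\tau}\big).$$
\end{proposition}

The proof uses \eqref{BM} and \eqref{LBM} only for $k\le e^{3\tau}$. By uniform approximation we may therefore assume in Sections 4 and 5 that $\theta=\om+\ddc\Phi$ is a smooth K\"ahler form.

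\section{Oscillation and mass}

The sets $\Om_t$ need not satisfy a scale-invariant Poincar\'e inequality. An inequality with constant $e^{Ct}$ will be enough.

\begin{lemma}\label{poinc}
Let $s\ge\tau$, $u\in W^{1,2}(\Om_s)$ and $\lambda<\lambda'$. At least one of the sets $\Om_{s+1}\cap\{u\le\lambda\}$ and $\Om_{s+1}\cap\{u\ge\lambda'\}$ has measure at most
$$
e^{Cs}\,\mu(\Om_s\cap\{\lambda<u<\lambda'\})^{1/2}\,\frac{\|\nabla u\|_{L^2(\Om_s)}}{\lambda'-\lambda}.
$$
\end{lemma}

\begin{proof}
By \eqref{nbhd}, the connected set $\Om_{s+1}$ is covered by $e^{Cs}$ balls of radius $c\rho e^{-s}$ whose fourfold enlargements lie in $\Om_s$. Chaining the Poincar\'e inequalities on these balls gives $\int_{\Om_{s+1}}|\tilde u-\ell|\le e^{Cs}\int_{\Om_s}|\nabla\tilde u|$ for some constant $\ell$. Apply this to the truncation $\tilde u$ of $u$ at the levels $\lambda,\lambda'$.
\end{proof}

\begin{lemma}\label{const}
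For $\eta,R>0$ there is $N(\eta,R)$ with the following property. If $t\ge\tau$, $\tau$ is large, and $u:\Om_t\to[0,1]$ is psh, then for some $s\in[2t,N(\eta,R)t]$ and some constant $\ell$,
$$\mu(\Om_s\cap\{|u-\ell|>\eta\})\le e^{-Rs}.$$
\end{lemma}

\begin{proof}
For $j\le d_t$, let $U_j(\zeta)$ be the sum of the $j$ largest values of $u$ on the fiber over $\zeta$. It is bounded and psh off the branch locus, so it extends to $\B_t$. The functions $M_j(s)=\sup_{\B_s}U_j$ are convex and nonincreasing, with values in $[0,d]$. Given $\delta>0$, there is $s=2^it$, $2\le i\le d^2/\delta+3$, with $M_j(s/2)-M_j(s)\le\delta$ for all $j$. Then $M_j(s)-M_j(s+1)\le2\delta/s$.

By Skoda's estimate and Lemma \ref{skoda}(b), every $U_j\circ\pi$ lies in $[M_j(s)-\eta/(4d),M_j(s)]$ on $\Om_{s+1}$, outside a set of measure $Ce^{-c\eta s/\delta}$. Outside that set, $u$ takes its values in $d$ intervals of length $\eta/(2d)$. Let $\ell$ be a median of $u$ on $\Om_{s+2}$. Each of $(\ell-\eta,\ell)$ and $(\ell,\ell+\eta)$ contains a subinterval of length $c\eta$ missing these intervals. Caccioppoli's inequality gives $\|\nabla u\|_{L^2(\Om_{s+1})}\le e^{Cs}$. For small $\delta$, Lemma \ref{poinc} proves the assertion at level $s+2$.
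\end{proof}

\begin{lemma}\label{osc}
If $t\ge d\tau$ and $m=m_{\theta+\om}(t)+e^{-\tau}$, then $\osc_{\Om_{Ct}}\Phi\le Ctm$.
\end{lemma}

\begin{proof}
Let $\ep$ be a small constant and $N$ a large one. In Steps 1 and 2 the constants $C$ do not depend on them. The functions $d_s$ and $m_{[\cR]}(s)$ are monotone and bounded. So there is $t_0\in[t,C(\ep,N)t]$ such that on $[t_0,Nt_0]$ the first is constant and the second drops by at most $\ep$. In this range $\Om_s=\Om_{t_0}\cap\pi^{-1}(\B_s)$.

Call a complex line through $0$ \emph{good} if it misses the branch locus in $\B_{t_0}\setminus\B_{Nt_0}$. By Crofton's formula, the other lines have measure at most $C\ep$.

Let $w=W\circ\pi$ be the trace potential of $\theta+\om$ at level $t_0$, and put $\varrho=Nt_0m$. By Jensen's formula, $|W|$ has mean at most $C\varrho$ on $\partial\B_s$ and on $\B_s$ for $t_0+2\le s\le Nt_0$. For $\ell\in[\min\Phi,\max\Phi]$, put $S_\ell=\pi_*|\Phi-\ell|$, and let $Q_\ell(s)$ be its mean on $\partial\B_s$. The function $S_\ell+W$ is psh, so
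\begin{equation}\label{poisson}
S_\ell\le CQ_\ell(s)-W\ \text{ on }\B_{s+1},\qquad Q_\ell(s')\le Q_\ell(s)+C\varrho\ \text{ for }s\le s'\le Nt_0 .
\end{equation}

\emph{Step 1. We show that}
\begin{equation}\label{back}
Q_\ell(3t_0)\le CQ_\ell(Nt_0/4)+C\varrho .
\end{equation}
Over the annulus in a good line $L$, each component of the preimage is a cylinder $(t_0,Nt_0)\times S^1$ covering it at most $d$ times. On these cylinders the Laplacian of $\Phi$ has total variation at most $Cm_L$, where $m_L$ is their $(\theta+\om)$-area. By Crofton's formula the mean of $m_L$ is at most $Cm$.

Expand $\Phi$ in a Fourier series on each cylinder. The zeroth coefficient differs from an affine function of $s$ by at most $CNt_0m_L$. For $2t_0\le s\le Nt_0/4$, the rest of the series has $L^2(S^1)$ norm at most $C\tau e^{-t_0/d}+Cm_L$. Extrapolate the affine function from $Nt_0/4$ and $Nt_0/2$, average over the good lines, and use \eqref{poisson} on the other lines. This gives
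$$
Q_\ell(s)\le C\ep\,Q_\ell(s-1)+CQ_\ell(Nt_0/4)+C\varrho,\qquad 2t_0\le s\le Nt_0/4 .
$$
Fix $\ep$ with $C\ep\le1/e$. Since $Q_\ell\le C\tau$, iteration gives \eqref{back}.

\emph{Step 2.} Choose $\ell$ minimizing $Q_\ell(3t_0)$, and call the minimum $Q$. By \eqref{poisson}, on $\Om_{4t_0}$ we have
\begin{equation}\label{sandwich}
|\Phi-\ell|\le O-w,\qquad O=CQ+\varrho .
\end{equation}
The psh function $u=\max(\Phi-\ell+w,-2O)$ has values in $[-2O,O]$ there, and $|u-(\Phi-\ell)|\le|w|$. Apply Lemma \ref{const} to $(u+2O)/(3O)$. Take $R$ so large that the image of the exceptional set has relative measure at most $\eta$ in $\B_s$. We obtain $s\le4N(\eta,R)t_0$ and $\ell'$ such that $S_{\ell'}$ has mean at most $C\eta O+C\varrho$ on $\B_s$. Moving $\ell'$ into the range of $\Phi$ only decreases $S_{\ell'}$.

Take $N\ge32N(\eta,R)$. The submean inequality for $S_{\ell'}+W$ and \eqref{back} give
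$$Q\le Q_{\ell'}(3t_0)\le C\eta Q+C\varrho .$$
For a small constant $\eta$ we conclude that $O\le C\varrho$.

\emph{Step 3.} Now $N$ is fixed, and $O\le Ctm$. Put $k=c/m\le e^\tau$. We may assume $k\ge1$, since $|\Phi|\le\tau$. By \eqref{sandwich} and Lemma \ref{skoda}(c),
$$\int_{\Om_{4t_0}}e^{k|\Phi-\ell|}\le e^{Ct}.$$
Then \eqref{LBM} with $h=k\ell$ gives $k(\ell-\Phi)\le Ct$ on $\Om_{4t_0+1}$. By \eqref{mean} and \eqref{nbhd}, also $k(\Phi-\ell)\le Ct$ there.
\end{proof}

\section{Decay of the mass}

\subsection{Energy}
Let $\Theta$ be a closed positive $(1,1)$-current with continuous potentials in a K\"ahler class. For continuous $u\le0$, the envelope $P_\Theta u$ is continuous. Put $\MA_\Theta(u)=(\Theta+\ddc P_\Theta u)^n$ and
$$
e_\Theta(u)=\frac1{n+1}\sum_{j=0}^n\int_M(-P_\Theta u)\,(\Theta+\ddc P_\Theta u)^j\wedge\Theta^{n-j}.
$$
We use three standard facts \cite{BB,GZ}. The measure $\MA_\Theta(u)$ is carried by $\{P_\Theta u=u\}$. The differential of $e_\Theta$ at $u$ is $-\MA_\Theta(u)$. If $a\le a'$ are bounded and $\Theta$-psh, then $(\Theta+\ddc a)^n\le(\Theta+\ddc a')^n$ on $\{a=a'\}$.

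If $\Theta_0\le\Theta$, then $P_{\Theta_0}u\le P_\Theta u\le u$, so these facts give $\MA_{\Theta_0}(u)\le\MA_\Theta(u)$. Integrating along segments,
\begin{equation}\label{mono}
0\le e_\Theta(u)-e_{\Theta_0}(u)\le e_\Theta(u')-e_{\Theta_0}(u')\qquad\text{if }u'\le u\le0 .
\end{equation}
In particular $e_\Theta(\lambda u)\le e_{\lambda\Theta}(\lambda u)=\lambda^{n+1}e_\Theta(u)$ for $\lambda\ge1$. If $a,g\le0$ are continuous and $\Theta$-psh, and $\lambda>0$, the comparison principle gives
\begin{equation}\label{comp}
\int_{\{a+\lambda<g\}}(\Theta+\ddc g)^n\le\int_{\{a<-\lambda\}}(\Theta+\ddc a)^n\le\frac{(n+1)e_\Theta(a)}\lambda .
\end{equation}
Write $e_k,P_k$ for $e_{k\theta},P_{k\theta}$. We need a Moser--Trudinger inequality; compare \cite{DGL}.

\begin{lemma}\label{MT}
If $e_1(u)\le E$ and $\lambda\ge CE>0$, then $\mu\{u\le-\lambda\}\le\exp\big(C\tau-c\lambda(\lambda/E)^{1/n}\big)$. Consequently $\int e^{-8u}\le e^{CE}$ if $E\ge\tau$.
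\end{lemma}

\begin{proof}
Let $Y=\{u\le-\lambda\}$ have positive measure, and put $H=\tau+\log(V/\mu(Y))$. Solve $(\theta+\ddc g)^n=V1_Y\mu/\mu(Y)$ with $\sup g=0$. By \eqref{gskoda} and $|\Phi|\le\tau$, we have $g>-CH$ on half of $Y$. Put $\eta=\min(1,\lambda/(2CH))$. Then \eqref{comp}, applied to $P_1u$, $\eta g$ and $\lambda/2$, gives $\eta^n\le CE/\lambda$. For $\lambda/E$ large this forces $\eta<1$ and $H\ge c\lambda(\lambda/E)^{1/n}$.
\end{proof}

\subsection{A monotone quantity}
Put $\bar k=e^{2\tau}$. For smooth $a\in\PSH(\bar k\theta)$, let $\cT(a)$ be the Aubin--Yau solution of
$$
(\bar k\theta+\om+\ddc\cT(a))^n=e^{\cT(a)-a}\om^n .
$$
The map $\cT$ is monotone and commutes with adding constants, so it extends to continuous $a$. We measure the singularity of $a$ at $x$ by
$$\Lambda(a)=-\cT(a)(x).$$
Since $\int e^{\cT(a)-a}=(\bar k+1)^nV$, inequality \eqref{BM} gives $\Lambda(0)\ge-C\tau$. For continuous $h\in\PSH(\bar k\theta)$ and $q>1$,
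\begin{equation}\label{sub}
\cT(a)\ge h-\log\|e^{h-a}\|_q-C_q .
\end{equation}
Indeed, if $\|e^{h-a}\|_q=c_q$, then $h+g$ is a subsolution, with $g$ as in Corollary \ref{aux}.

Let $a\in\PSH(k\theta)$, $k\le e^\tau$. Apply Lemma \ref{ext} with $\psi=2(k\Phi+a)$ and $h=2k\Phi$, and then \eqref{sub} with $q=2$ to $(h'-(2k+K)\Phi)/2$. We get
\begin{equation}\label{seed0}
\Lambda(a)\le\log\|e^{-a}\|_{L^4(\Om_s)}+Cs,\qquad s\ge\tau .
\end{equation}

For $1\le k\le e^\tau$ define
$$
\gamma(k,E)=\frac1E\sup\{\Lambda(a):a\in\PSH(k\theta)\cap C^0(M),\ a\le0,\ e_k(a)\le E\}.
$$
Smooth K\"ahler potentials give the same supremum. Let $a'$ be such a competitor for $\gamma(k,E')$, and let $(a_E)_{0\le E\le E'}$ be the weak geodesic from $0$ to $a'$ \cite{Ch}. It is convex in $E$, and $e_k(a_E)$ is linear. It is a uniform limit of smooth paths that are jointly $k\theta$-psh on the product of $M$ and a strip.

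For such a path the form $\bar k\theta+\om+\Ric(\om)+\ddc a$ is nonnegative on the product. By the maximum principle argument of Schumacher and P\u aun (\cite{S}, \cite[Section 3]{P}), fiberwise twisted K\"ahler--Einstein metrics with nonnegative twisting form fit together to a nonnegative form on the total space. Hence $\cT(a_E)(x)$ is convex in $E$, and
\begin{equation}\label{geo}
e_k(a_E)\le E,\qquad\Lambda(a_E)\ge\frac E{E'}\Lambda(a')-C\tau .
\end{equation}

\begin{lemma}\label{gamma}
For $E'\ge E\ge C\tau$ we have $c_0\le\gamma(k,E)\le C$ and $\gamma(k,E')\le\gamma(k,E)+C\tau/E$, where $c_0=c_0(n)>0$.
\end{lemma}

\begin{proof}
The last inequality is \eqref{geo}. The upper bound follows from \eqref{sub} with $h=0$ and Lemma \ref{MT}. For the lower bound it now suffices to show $\limsup_{E'\to\infty}\gamma(k,E')\ge2c_0$.

Take coordinates $z$ at $x$ and a cutoff $\chi$ equal to $1$ near $x$, with small support. Put $u_s=(n+1)\chi\log(|z|^2+e^{-2s})$. In this paragraph $O(1)$ may depend on everything except $s$. There is $k''\ge k$ such that every $u_s$ is $k''\theta$-psh, and
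$$e_k(u_s)\le e_{k''}(u_s)\le\int|u_s|(k''\theta+\ddc u_s)^n\le C_ns+O(1).$$
The submean inequality on $\{|z|<e^{-s}\}$ and the value of $\int e^{\cT(a)-a}$ give $\cT(P_ku_s)(x)\le-2(n+1)s+2ns+O(1)$. Let $s\to\infty$.
\end{proof}

\subsection{The main step}

\begin{lemma}\label{key}
There are constants $N$ and $\ep>0$ with the following property. Suppose $K\le k\le k'\le e^\tau$, $t\ge\tau/\ep^2$, and
$$k\,m_\theta(t)\le\ep,\qquad\gamma(k',Nt)\ge\gamma(k,t)-\ep .$$
Then $k'm_\theta(Nt)\le C$.
\end{lemma}

\begin{proof}
We will choose a large $R$, then $N$, then $\ep$; any smaller constant $\ep$ also works. Until Step 5 the constants $C$ do not depend on these choices. Take a smooth competitor for $\gamma(k',Nt)$ whose $\Lambda$ is within $1$ of the supremum. Let $a_E$ be its geodesic, and put $a=a_t$. By \eqref{geo} and Lemma \ref{gamma},
\begin{equation}\label{near}
\Lambda(a)\ge(\gamma(k,t)-2\ep)t,\qquad\Lambda(a_E)\ge c_0E/2\quad(t\le E\le Nt).
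\end{equation}

\emph{Step 1. The function $a$ is very negative on a subset of $\Om_s$ that is not too small.} By \eqref{seed0} and \eqref{near}, there is $c_1\in(0,1)$ such that $\int_{\Om_s}e^{-4a_E}\ge e^{c_0E}$ when $s=c_1E$ and $t\le s\le c_1Nt$. By Lemma \ref{MT} and the Cauchy--Schwarz inequality, $\Om_s\cap\{a_E\le-c_0E/8\}$ has measure at least $e^{-CE}$. Convexity gives $a\le(t/E)a_E$. With $\beta=c_0/32$ we get
\begin{equation}\label{seed}
\mu(\Om_s\cap\{a\le-4\beta t\})\ge e^{-C_2s},\qquad t\le s\le c_1Nt .
\end{equation}

\emph{Step 2. The two energies of $a$ almost agree.} Suppose $e_k(a)\le\lambda^{-n-1}t$ for a constant $\lambda\in(1,2)$. Then $a^*=P_k(\lambda a)$ competes for $\gamma(k,t)$. For large $\tau$, the function $h=(\cT(a^*)-\Phi)/\lambda$ is $\bar k\theta$-psh. As $a^*\le\lambda a$, we have $\|e^{h-a}\|_\lambda\le e^{C\tau}$. So \eqref{sub} gives
$$\gamma(k,t)\,t\ge\Lambda(a^*)\ge\lambda\Lambda(a)-C\tau .$$
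For $\lambda=1+8\ep/c_0$ this contradicts \eqref{near}. Since $e_{k'}(a)\le t$, it follows that
\begin{equation}\label{defect}
e_{k'}(a)-e_k(a)\le C\ep t .
\end{equation}

Put $b=P_k(a/2)$ and $u=\max(a,b)$. Then $a\le u\le a/2$ and $P_ku=b$, so $e_k(u)=e_k(a/2)$. The current $\Theta=k'\theta+\frac12\ddc a$ dominates $\theta$. By \eqref{mono}, the cocycle property of the energy, and \eqref{defect},
$$
e_1(u-a/2)\le e_\Theta(u-a/2)=e_{k'}(u)-e_{k'}(a/2)\le e_{k'}(u)-e_k(u)\le C\ep t .
$$
Where $b\le a$ we have $u-a/2=a/2$. Lemma \ref{MT} therefore gives
\begin{equation}\label{gap}
\mu\{b\le a\le-\beta t/2\}\le\exp(-c\,\ep^{-1/n}t).
\end{equation}

\emph{Step 3. The function $b$ is very negative on almost all of $\Om_s$.} Let $w$ be the trace potential of $k\theta$ at level $t$. Then $\max(b+w,-2\beta t)$ is psh on $\Om_{t+1}$ with values in $[-2\beta t,0]$. By Lemma \ref{const} there is $s\in[2t,2N(1/8,R)t]$ such that this function is within $\beta t/4$ of a constant on $\Om_s$, outside a set of measure $e^{-Rs}$. Fix $N$ with $c_1N\ge 2N(1/8,R)+1$.

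If $R>C_2$, then \eqref{seed} and $b\le a/2$ show that the constant is at most $-7\beta t/4$. By Lemma \ref{skoda}(c), $w\ge-\beta t/2$ outside a set of measure $Ce^{-ct/\ep}$. So, for small $\ep$, we have $b\le-\beta t$ on $\Om_s$ outside a set of measure $2e^{-Rs}$. With \eqref{gap}, this gives
$$\mu(\Om_s\cap\{-\beta t<a<-\beta t/2\})\le3e^{-Rs}.$$

\emph{Step 4. The function $a$ is very negative on all of $\Om_{s+2}$.} Integration by parts gives $\|\nabla\max(a,-\beta t)\|_2^2\le Ck't\le e^{Cs}$. Apply Lemma \ref{poinc}. For large $R$, \eqref{seed} excludes its first alternative, so
$$\mu(\Om_{s+1}\cap\{a\ge-\beta t/2\})\le e^{-Rs/3}.$$
Put $j=2Rs/(3\beta t)$. Since $a\le0$, we have $\int_{\Om_{s+1}}e^{j(a+\beta t/2)}\le V+1$. Apply \eqref{LBM} to $h=j(k'\Phi+a+\beta t/2)\in\PSH(jk'\om)$. On $\Om_{s+2}$ it gives $a+\beta t/2\le Cs/j\le Ct/R$. So for large $R$,
$$a\le-\beta t/4\quad\text{on }\Om_{s+2}.$$

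\emph{Step 5.} The function $G=G_{s+2}-K(\Phi-\min\Phi)$ is $K\theta$-psh, and $-Ct\le G\le0$. Choose a constant $\eta\le1/2$ with $\eta G>-\beta t/8$. On $\Om_{s+2}$ we have $a+\beta t/8<\eta G$ and
$$k'\theta+\eta\ddc G\ge\tfrac12k'\theta+c\eta\,e^{2s}\ddc|\pi|^2 .$$
Now \eqref{comp} and $e_{k'}(a)\le t$ give $k'm_\theta(s+2)\le C$. Finally $s+2\le Nt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Put $k_*=\min\big(e^\tau,\ep/(4m_\om(2\tau))\big)$. By Lemma \ref{skoda}(d) it suffices to prove $\osc_{\Om_{C\tau}}\Phi\le C\tau/k_*$. This is clear if $k_*\le K$, so assume $k_*>K$.

Call $(k,t)$ \emph{controlled} if $k\ge K$, $t\ge\tau/\ep^2$ and $k\,m_\theta(t)\le\ep$. By \eqref{jensen}, $(K,C\tau)$ is controlled for a large $C$.

Let $(k,t)$ be controlled with $k\le k_*$. Among the numbers $2^ik\le k_*$, $i\ge0$, let $k'$ be the largest with $\gamma(k',Nt)\ge\gamma(k,t)-\ep$. Put $k'=k$ if there is none. In either case $k'm_\theta(Nt)\le C$, by Lemma \ref{key} or by monotonicity. Lemma \ref{osc} gives $k'\osc_{\Om_{Ct}}\Phi\le Ct$. By \eqref{jensen}, the pair $(2k',t')$ is then controlled for $t'=C't$, with a constant $C'\ge N$. If $2k'\le k_*$, Lemma \ref{gamma} and the choice of $k'$ give
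$$
\gamma(2k',t')\le\gamma(2k',Nt)+C\ep^2\le\gamma(k,t)-\ep/2 .
$$
Since $c_0\le\gamma\le C$, after boundedly many steps we reach a controlled pair $(k,t)$ with $k>k_*$ and $t\le C\tau$. Lemma \ref{osc} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{BMthm}}

Fix $x\in M$ and a projection at $x$ of scale comparable to $\rho_0$. For every $\tau_0$ larger than a constant depending also on $A'$, the triple $(\pi,\Phi,\tau_0)$ is $(A+1)$-admissible. We describe a step that either stops or produces a new admissible triple.

Let $(\pi,\Phi,\tau)$ be admissible and put $r=r(\tau)$. By Proposition \ref{core}, for $t=C\tau$ we have
$$
\osc_{\Om_t}\Phi\le O:=\min\big(2\rho^2\tau,\ C\tau(r^2+e^{-\tau})\big).
$$
We may assume $KO\le t$. If $2r(s)$ is separating at $x$, then Lemma \ref{root}, applied to the separating map, gives $r(s+C)\le r(s)/2$. Hence there is $\kappa=\kappa(n,D,v)\in(0,1/2)$ such that one of the following holds:
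\begin{enumerate}
\item $r\le e^{-\kappa\tau}$;
\item $r>e^{-\kappa\tau}$, and $[r,\rho]$ contains a radius that is not separating at $x$.
\end{enumerate}
In case (1) we stop. In case (2) define
$$
\Phi'=\max\Big(\Phi-\sup_{\Om_t}\Phi-3O,\ \frac OtG_{4t}\Big)\ \text{ on }\Om_t,\qquad\Phi'=\frac OtG_{4t}\ \text{ elsewhere}.
$$
The second entry of the maximum is the larger one near $\partial\Om_t$, and the first is the larger one on $\Om_{3t}$. So $\Phi'$ is continuous and $\om$-psh, it differs from $\Phi$ by a constant on $\Om_{3t}$, and $|\Phi'|\le9O\le C\tau r^2$.

Take a projection $\pi'$ at $x$ of scale $\rho'\in[cr,r/4]$, and let $\tau'$ be a large constant multiple of $\tau$. Then $C_1\rho'^{-2}\le e^{\tau'}$ and $|\Phi'|\le\rho'^2\tau'$. Lemma \ref{root} for $\pi'$, applied to the components of $\pi$, gives $\Om'_{\tau'}\subset\Om_{3t+1}$. Thus \eqref{LBM} at level $3t$ implies \eqref{BM} for $(\pi',\Phi',\tau')$, with a new constant that depends only on $n,D,v$ and the old one. The new triple is admissible.

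Since $\rho'\le r/4$, the nonseparating radii found at different steps lie in different dyadic intervals. By \eqref{count}, case (2) occurs at most $I$ times. So we stop with $\tau_0\le\tau\le C\tau_0$, and the final function differs from the original $\Phi$ by a constant on the final $\Om_\tau$. By \eqref{nbhd} and $\rho\ge e^{-\tau}$, the final $\Om_t$ contains $B(x,e^{-C_3\tau_0})$, where $C_3=C_3(n,D,v,A)$. Hence
$$
\osc_{B(x,e^{-C_3\tau_0})}\Phi\le C\tau e^{-2\kappa\tau}\le e^{-\kappa\tau_0}
$$
for all $x$ and all large $\tau_0$. This proves the theorem with $\alpha=\kappa/C_3$.\hfill$\square$

\section{Applications}

\subsection{The Monge--Amp\`ere equation}

\begin{proof}[Proof of Theorem \ref{main}]
First let $f$ be smooth and positive. We know that $|\varphi|\le C$. We verify \eqref{BM0} by comparison with an auxiliary solution, as in Guedj--Lu \cite{GL}. Let $h\in\PSH(k\om)$ be smooth, with $\int e^{h-k\varphi}=1$. The set $Y=\{h-k\varphi\ge\lambda\}$ has measure at most $e^{-\lambda}$. Put $q=(1+p)/2$. By H\"older's inequality, $\|(k+1)^nf1_Y\|_q\le c_q$ for $\lambda=A(n,p)\log k+C$. Take the corresponding $g$ from Corollary \ref{aux}. At a maximum point of $h+g-(k+1)\varphi$,
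$$\om_g^n\le\big((k+1)\om+\ddc(h+g)\big)^n\le(k+1)^nf\om^n .$$
So this point is not in $Y$, and $h-k\varphi\le\lambda+C$ on $M$. This gives \eqref{BM0} for smooth $h$, and hence for continuous $h$. Theorem \ref{BMthm} applies.

For general $f$, approximate in $L^p$ by smooth positive densities. The solutions are uniformly H\"older. A subsequence converges uniformly to a solution of \eqref{MA}, which is $\varphi$ by uniqueness.

The distance estimate follows by the argument of Y.~Li \cite{YLi}. The function $u=d_{\om_\varphi}(y,\cdot)$ satisfies $|\nabla u|_\om^2\le C(n+\Delta_\om\varphi)$. Integrating against a Cheeger--Colding cutoff function \cite{CC} and using the H\"older bound on $\varphi$, we get
$$\int_{B(x,r)}|\nabla u|^2\le Cr^{2n-2+\alpha},\qquad r\le1 .$$
The Poincar\'e inequality and summation over dyadic balls give $|u(x)-u(y)|\le Cd_\om(x,y)^{\alpha/2}$.
\end{proof}

\noindent\textit{Remark:} The Ricci-flat metrics on a Calabi--Yau manifold whose classes lie in a bounded set have bounded diameter \cite{T}. So Theorem \ref{main} is uniform as their classes approach any nef and big class, rational or not. For polarized manifolds the volume bound is automatic, and \cite[Theorem 6]{GSS} allows $d_\om$ in Theorem \ref{main} to be replaced by the Fubini--Study length distance, with a smaller exponent.

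\subsection{Envelopes}

\begin{proof}[Proof of Theorem \ref{env}]
The function $\Phi=P_\om u$ is continuous and $|\Phi|\le A'$. Let $h\in\PSH(k\om)$ satisfy $\int e^{h-k\Phi}=1$. Then $\int e^{h-ku}\le1$, and \eqref{mean} with $r=k^{-1/\delta}$ gives $h\le ku+(2n/\delta)\log k+C$. By the definition of the envelope, the same inequality holds with $\Phi$ in place of $u$. This is \eqref{BM0}.
\end{proof}

\end{document}
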